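\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\D}{\mathcal D}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}\ }

\title{BEYOND DELSARTE'S METHOD. THE KISSING PROBLEM IN HIGH DIMENSIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

How many unit balls with disjoint interiors can touch one unit ball in ${\bf R}^n$? The answer is the {\it kissing number} $k(n)$. More generally, let $A(n,s)$ be the largest size of a {\it spherical $s$-code}, a subset of ${\bf S}^{n-1}$ in which distinct points have scalar product at most $s$. Then $k(n)=A(n,1/2)$.

The basic tool for upper bounds is Delsarte's method \cite{DGS}. If $f$ is a nonnegative combination of Gegenbauer polynomials with constant coefficient 1, and $f\le0$ on $[-1,s]$, then $A(n,s)\le f(1)$. Denote the infimum of these bounds by $D(n,s)$. It gives the exact values of $k(8)$ and $k(24)$ \cite{Lev,OdS}, but not those of $k(3)$ and $k(4)$. Musin \cite{Mus} extended the method by adding geometric information which the linear program does not contain. In this way he reproved $k(3)=12$ and proved $k(4)=24$. Semidefinite programming \cite{BV} has since improved on $D(n,1/2)$ in many small dimensions.

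In high dimensions the best exponents have all come from Delsarte's method itself. Kabatiansky and Levenshtein \cite{KL} proved in 1978 that $k(n)\le e^{(0.27791\ldots+o(1))n}$. In 2026 OpenAI \cite[Chap.~2]{OAI} lowered the exponent to $0.27491$, and then Salmon \cite{Sal1} found the limit of the method. Let $K,E$ be the complete elliptic integrals of modulus $\kappa\in(0,1)$, and let $K',E'$ be those of modulus $\kappa'=\sqrt{1-\kappa^2}$. Put
\begin{equation}\label{R}
s=\frac{K-E}{\kappa K},\qquad R(s)=\frac12\log\frac{\sqrt\kappa\,K}{\pi}+\frac{K'(2E-\kappa'^2K)}{2\pi}.
\end{equation}
This parametrizes $0<s<1$. Salmon's theorem \cite[Theorem 1.1]{Sal1} says that
\begin{equation}\label{Salmon}
D(n,s)=e^{(R(s)+o(1))n},\qquad R(1/2)=0.2749027991\ldots
\end{equation}
(The form (\ref{R}) is that of \cite[(1.4)]{Sal2}.) To our knowledge, $R(s)$ is the best known upper bound on the exponent of $A(n,s)$.

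We prove that it is never the true exponent: {\it for every $0<s<1$, the number $A(n,s)$ is exponentially smaller than $D(n,s)$}. Thus the gap that Musin closed in dimensions three and four is exponentially wide in high dimensions. The proof is by contradiction, and we do not compute the gain.

The idea is as follows. In a code of size $e^{(R(s)+o(1))n}$, the distribution of scalar products near a value $\tau$ must oscillate with a definite frequency $\beta(\tau)$. Such an oscillation makes sums of code points behave like an integral lattice, with a scale fixed by $\beta(\tau)$. But $\beta(\tau)$ is not constant, and one lattice cannot have two nearly equal scales.

The harmonic function of Section 3 is a relative of the obstacle solutions of \cite{Sal1,Sal2}, from which potential theory in this problem originates, following \cite[Chap.~1]{OAI}. There it limits what linear programming can prove; we use it to describe extremal codes. The passage from a biased scalar product to additive structure is in the spirit of the approximate duality of Ben-Sasson and Zewi \cite{BZ}. The last step is an argument on sums of dilates, cf.\ \cite{Bukh}.

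\section{The main theorem}

Fix $s\in(0,1)$ and write $R=R(s)$, $m=n-2$. The dimension $n$ runs through an infinite set of integers, and sets and measures depend on $n$. We write $\bf g$ for a standard Gaussian vector in ${\bf R}^n$, independent of everything else. A subset is {\it large} if its proportion, or its measure, is at least $e^{-o(n)}$. An $s$-code $X\subset{\bf S}^{n-1}$ is {\it extremal} if $|X|=e^{(R+o(1))n}$.

Suppose we are given $\sigma,\tau_0>0$ and a positive, continuous, strictly decreasing function $\beta(\tau)$ on $[0,\tau_0]$.

\medskip\noindent{\bf Definition.} The law $\mu$ of a random vector $\bf x$ is {\it flat} if there is a Gaussian vector $\bf y$, with any mean and with covariance $d\cdot{\rm Id}$, $1/2\le d\le1$, such that uniformly over Borel sets $Y$
\begin{equation}\label{flat}
{\rm P}({\bf x}+\sigma{\bf g}\in Y)\le e^{o(n)}\,{\rm P}({\bf y}+\sigma{\bf g}\in Y)^{1/2}.
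\end{equation}
A finite set in ${\bf R}^n$ is {\it resonant} if for each $\tau\in[0,\tau_0]$ it carries a flat probability measure $\mu$, uniform when $\tau=0$, such that for some numbers $\beta_n\to\beta(\tau)$
\begin{equation}\label{res}
\Bigl|\iint e^{i\beta_n x\cdot y}\,d\mu(x)\,d\mu(y)\Bigr|\ge e^{-o(n)}.
\end{equation}

Note that a flat measure stays flat after conditioning on a large set.

\begin{lemma}\label{L1}
There are $\sigma,\tau_0,\beta(\cdot)$, depending only on $s$, such that $\sqrt m\,X$ is resonant for every extremal code $X$.
\end{lemma}

\begin{lemma}\label{L2}
Whatever $\sigma,\tau_0,\beta(\cdot)$ are, there is no sequence of nonempty finite sets $X\subset{\bf R}^n$ all of whose large subsets are resonant.
\end{lemma}

\begin{theorem}
For every $0<s<1$ there is $c(s)>0$ such that
$$A(n,s)\le e^{(R(s)-c(s))n}\qquad\mbox{for all sufficiently large } n.$$
\end{theorem}

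\begin{proof}
Otherwise, after discarding points if necessary, we have extremal codes in infinitely many dimensions. Their large subsets are extremal too. So Lemma \ref{L1} contradicts Lemma \ref{L2}.
\end{proof}

Combining this with (\ref{Salmon}), which is not used anywhere else, we get

\begin{cor}
There is $c>0$ such that $k(n)\le e^{-cn}D(n,1/2)$ for all sufficiently large $n$. In particular, $\limsup\frac1n\log k(n)<R(1/2)$.
\end{cor}

Lemma \ref{L1} is proved in Sections 3--5. Lemma \ref{L2} is proved in Section 6, which can be read independently.

\section{An annulus and its contours}

For $|w|<1$ and $-1\le t\le1$ put
$$\ell_t(w)=-\tfrac12\log|1-2tw+w^2|,\qquad u_t(w)=\frac{tw-w^2}{1-2tw+w^2},$$
$$V(w)=R+\max_{t}\bigl(\ell_t(w)+\tfrac12\log(1-t^2)\bigr).$$
Then $d\ell_t=\Re(u_t\,dw/w)$. For real $w$ we have $V(w)=R$, attained only at $t=w$. For nonreal $w$ the choice $t=\Re w$ shows that $V(w)>R$.

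Let $\beta_0=\kappa K/\pi$, $\beta_1=K/\pi$ and $a^2=s\beta_0\beta_1=\beta_1^2(1-E/K)$. Then $0<a<\beta_0$, because $E>\kappa'^2K$. On the quadrant $\Re y\ge0$, $\Im y\le0$, completed by $\infty$, define
$$Q(y)=\sqrt{(y^2+\beta_0^2)(y^2+\beta_1^2)},\qquad Z(y)=\int_0^y\frac{z^2+a^2}{Q(z)}\,dz,\qquad T=\frac Zy,$$
$$J=\sqrt{(1+2Z)^2-4y^2},\qquad u=\frac{J-1}2,\qquad w=\frac{u}{u+1}\cdot\frac{1+2Z+J}{2y}.$$
The roots are positive for $y>0$. Let $\iota=u(\infty)$, $r_*=\iota/(1+\iota)$ and $I=[r_*,s]$.

\begin{lemma}\label{L3}
The map $w$ is a homeomorphism, conformal inside, of the quadrant onto a region
$$\Omega=\{\rho e^{i\theta}:\ 0\le\theta\le\pi/2,\ \rho_1(\theta)\le\rho\le\rho_2(\theta)\}\subset\{0<|w|<1\}.$$
Regard $u,T$ as functions on $\Omega$. Let $\D$ be the annulus formed by $\Omega$ and its reflections in the axes, and extend $u$ to $\D$ by reflection. Let $\varphi=\int u\,dw/w$ with $\varphi(r_*)=-\log(1-r_*)$. Then $v=\Re\varphi$ is single-valued and symmetric in both axes, and:

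(i) $\Omega\cap{\bf R}=I$, and $u,T$ are analytic near $I$. On $I$, $u$ decreases from $\iota$ to $0$, with $u'\ne0$ except at $r_*$, and $T$ decreases from $1$ to $s$, with $T'\neq0$ except at $s$. Inside $\Omega$ we have $\Im u<0$ and $\Im T<0$.

(ii) On the inner boundary, $v=-\log(1-|w|)$.

(iii) On the outer boundary, $v=V$; in particular $v(s)=R$. On the outer arc of $\Omega$ the maximum defining $V$ is attained only at $t=T(w)$. The function $V$ is smooth near $s$.
\end{lemma}

\begin{proof}
{\bf 1.} The boundary of the quadrant has four sides.

On the {\it real side} $y>0$ the derivative $Z'$ increases from $s$ to 1, since $a<\beta_0$. So does $T$, and $dT/dy>0$.

On the {\it outer side} $y=-i\beta$, $0\le\beta\le\beta_0$, we have
$$T=\frac1\beta\int_0^\beta\frac{a^2-x^2}{|Q(-ix)|}\,dx.$$
The integrand decreases, and the integral up to $\beta_0$ is $a^2K/\beta_1-\beta_1(K-E)=0$. Thus $T$ decreases strictly from $s$ to $0$. {\it We define $\beta(\tau)$ as the inverse function}, so that $\beta(0)=\beta_0$.

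On the {\it vertical side} $y=-i\beta$, $\beta_0\le\beta\le\beta_1$, the function $Z$ is real. It decreases from $0$ to $a^2K'/\beta_1-\beta_1E'$, which is $-1/2$ by Legendre's relation.

On the {\it inner side} $y=-i\beta$, $\beta\ge\beta_1$, we have $Z=-\frac12-i\beta q$, where $q$ is real, $q(\beta_1)=0$ and $(\beta q)'>1$. Here $J^2=4\beta^2(1-q^2)$.

It follows that $Z=y-\frac12+O(1/y)$ at infinity. Also $\Im T\le0$ on the boundary, so $\Im T<0$ inside.

\step2 As a function of $-y^2$, $J^2$ is holomorphic in the upper half-plane and continuous up to the boundary, including $\infty$. It is real on the boundary except on the outer side, where $J^2=1+4\beta^2(1-T^2)-4i\beta T$. Cauchy's formula and $J(0)=1$ give
\begin{equation}\label{J}
J^2=1+\frac8\pi\int_0^{\beta_0}T(-ix)\,\frac{y^2\,dx}{y^2+x^2}.
\end{equation}
Hence $\Im J^2<0$ inside, $\Re J>0$, and $J>1$ on the real, vertical and inner sides. Moreover, $J$ increases with $y>0$, and it continues to increase along the inner side as $\beta$ decreases from $\infty$.

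Since $(1+2Z+J)(1+2Z-J)=4y^2$, the function $w$ has no zeros and satisfies $(u+1)w^2-JTw+u=0$. That is, $u=u_T(w)$. Also $w(0)=s$. For $p=w/(1-2Tw+w^2)$ we get $(1-T^2)p^2-Tp+u(u+1)=0$, while $u(u+1)=y(T-y(1-T^2))$. The root $p=y$ is excluded at $y=0$. So, with $\zeta=(w+1/w)/2$,
\begin{equation}\label{p}
p=\frac{T}{1-T^2}-y,\qquad \zeta=T+\frac1{2p},\qquad \frac Jp=\frac1w-w.
\end{equation}

\step3 The real side goes into the positive real axis, and the vertical side into the positive imaginary axis. On the inner side
$$w=\frac u{u+1}e^{i\theta},\qquad \cos\theta=q,\qquad \sin\theta=\frac J{2\beta}.$$
Here $q'>(1-q)/\beta>0$. So as $\beta$ decreases, $\theta$ increases from $0$ to $\pi/2$, and $|w|$ increases.

On the outer side $\Im\zeta<0$ for $\beta>0$, so $|w|<1$ and $\Im w>0$. By (\ref{p}),
\begin{equation}\label{N}
N:=2p^2\frac{d\zeta}{d\beta}=\Bigl|\frac{dT}{d\beta}\Bigr|\,\frac{1+2\beta^2(1-T^2)-4i\beta T}{1-T^2}-i,\qquad \frac{d\log w}{d\beta}=-\frac N{pJ}.
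\end{equation}
For $0<\beta<\beta_0$ we have $-\pi/2<\arg N<\arg J^2<0<\arg p<\pi/2$. Therefore $\arg w$ increases from $0$ to $\pi/2$.

Both arcs are thus polar graphs, and the argument principle gives the assertion about $\Omega$. Near $y=0$ and $y=\infty$, the map $w$ is analytic in $y$ and $1/y$ respectively, with nonzero derivative. This gives (i). Since $u$ is real on the axes, $v$ extends by reflection. On the inner arc $u=|w|/(1-|w|)$, which gives (ii).

\step4 From $u=u_T(w)$ and (\ref{p}) we obtain
\begin{equation}\label{phi}
\varphi=\varphi(s)+\frac12\log\frac{1-T^2}{1-2Tw+w^2}+\int_0^y y\,dT.
\end{equation}
On the outer side the last term is imaginary. There $\Re p=T/(1-T^2)$, so $T$ is a critical point in the definition of $V$. With $t=\tanh x$, the function $4|\zeta-t|^2/(1-t^2)^2$ equals
$$\tfrac14|\zeta-1|^2e^{4x}+(|\zeta|^2-\Re\zeta)e^{2x}+{\rm const}+(|\zeta|^2+\Re\zeta)e^{-2x}+\tfrac14|\zeta+1|^2e^{-4x}.$$
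For $\Re\zeta\ge0$ its derivative has exactly one zero, which is simple, by Descartes' rule. So (iii) will follow from $\varphi(s)=R$.

Let $y\to+\infty$ in (\ref{phi}) and integrate by parts. We get
$$\varphi(s)=\frac12+\int_0^\infty(1-Z')\log y\,dy,\qquad \int_0^\infty(1-Z')\,dy=\frac12.$$
Put $y_0=\sqrt{\beta_0\beta_1}$. The measure $dy/Q$ has mass $K'/\beta_1$ and is invariant under $y\mapsto y_0^2/y$, and $d(Q/y)=(y^2-y_0^4/y^2)\,dy/Q$. Integrating over $[y_0^2/Y,Y]$, we find
$$\int Z'\log\frac y{y_0}\,dy=\frac12\int\log\frac y{y_0}\;d\frac Qy
=Y\log\frac Y{y_0}-Z(Y)+\Bigl(a^2-\frac{\beta_0^2+\beta_1^2}2\Bigr)\frac{K'}{\beta_1}+o(1).$$
Hence $\varphi(s)=\frac12\log y_0+\bigl(\frac12(\beta_0^2+\beta_1^2)-a^2\bigr)K'/\beta_1=R$.
\end{proof}

Since $rv'(r)=u(r)$, the function $v$ increases on $I$ and is strictly concave in $\log r$. Also
\begin{equation}\label{vless}
v(r)<-\log(1-r)\qquad(r_*<r\le s).
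\end{equation}
Let $h(x)=(1+x)\log(1+x)-x\log x$. Define continuous functions
$$\alpha(x)=\begin{cases}\max\limits_{r\in I}\,(v(r)-x\log r),&0\le x\le\iota,\\ h(x),&x\ge\iota,\end{cases}$$
$$b(t)=\begin{cases}\max\limits_{r\in I}\,(v(r)-\ell_{|t|}(r)),&-1\le t\le-s,\\ R+\frac12\log(1-t^2),&|t|\le s.\end{cases}$$
Note that $u_t(r)$ increases with $t$. So the maxima are attained only at the points $r_x$ and $\tilde r_t$ given by $u(r_x)=x$ and $T(\tilde r_t)=|t|$. They are nondegenerate for $x<\iota$ and $t<-s$. We have $\alpha(0)=R$, and $b(t)\le b(-s)<R$ for $t\le-s$. Put
$$U_x(w)=\alpha(x)+x\log|w|-v(w),\qquad W_t(w)=b(t)+\ell_t(w)-v(w).$$

\begin{lemma}\label{L4}
There are contours $\Gamma_x$ $(x\ge0)$ and $\tilde\Gamma_t$ $(-1\le t\le s)$ in $\D$, of bounded length and going once around $0$, with $U_x\le0$ on $\Gamma_x$ and $W_t\le0$ on $\tilde\Gamma_t$. Moreover:

(i) $\Gamma_x$ is the inner boundary for $x\ge\iota$, and $\tilde\Gamma_t$ is the outer boundary for $|t|\le s$.

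(ii) For $x\le\iota$, $\Gamma_x$ depends continuously on $x$ and crosses the real axis at $\pm r_x$. For $x<\iota$ these are the only zeros of $U_x$ on it.

(iii) For $t<-s$, $\tilde\Gamma_t$ crosses the real axis at $\pm\tilde r_t$, and $-\tilde r_t$ is the only zero of $W_t$ on it. Outside any fixed neighbourhood of $-I$ we have $W_t\le-c<0$ on $\tilde\Gamma_t$, uniformly in $t$.
\end{lemma}

\begin{proof}
{\bf 1.} The inequalities in case (i) follow from Lemma \ref{L3}(ii),(iii).

For (ii), move each point of the circle $|w|=r_x$ radially to the nearest point of $\D$. Inside $\Omega$ we have $\partial_\theta U_x=\Im u<0$. So it suffices to check that $U_x<0$ at the nonreal boundary points of this contour. On the outer boundary these have $|w|\le r_x$, and so $U_x\le v(r_x)-V(w)<0$. On the inner boundary they have $|w|\ge r_x>x/(1+x)$, and so $U_x\le v(r_x)+\log(1-r_x)<0$.

\step2 For (iii) we reflect, and consider $W=b(-t)+\ell_t-v$ on $\Omega$ for $s\le t\le1$. We claim that $W$ has negative derivative along both open arcs, in the direction of increasing $\theta$.

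On the outer arc, (\ref{p}) and (\ref{N}) give
$$\frac{dW}{d\beta}=-(t-T)\Re\frac{N}{1-2p(t-T)}.$$
The denominator equals $(1-2tT+T^2)/(1-T^2)-2i\beta(t-T)$. Like $N$, it lies in the open fourth quadrant. So the derivative is negative.

On the inner arc $dW=(\Re u_t-u)\,d\log|w|-\Im u_t\,d\theta$, and $\Re u_t\le|w|/(1-|w|)=u$. A direct calculation shows that $\Im u_t$ has the sign of $t(J^2+1)-q(J^2-1)$. This is positive if $q\le s$. For $q>s$ it is enough to prove that $J^2<(1+s)/(1-s)$. We have
$$\pi(1-s)\beta_0=E-(1-\kappa)K<1,$$
because the middle expression has derivative $E/(1+\kappa)$ and tends to 1 as $\kappa\to1$. If $\beta\le\pi\beta_0/2$, then
$$J^2=4\beta^2(1-q^2)<\pi^2\beta_0^2(1-s^2)<\frac{1+s}{1-s}.$$
If $\beta>\pi\beta_0/2$, then (\ref{J}) gives
$$J^2-1\le\frac{8s\beta_0}{\pi(1-4/\pi^2)}<\frac{2s}{1-s}.$$
This proves the claim.

\step3 Let $t>s$. Critical points of $W$ satisfy $T(w)=t$, so the only one in $\Omega$ is $\tilde r_{-t}$. Follow the curve of steepest descent from this point into $\Omega$; for $t=1$ follow the inner arc. The curve cannot return to $I$, where $W\ge0$. If it meets one of the arcs, continue along that arc. We reach the imaginary axis with $W$ strictly decreasing.

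The path must cross the region at distance between $\delta/2$ and $\delta$ from $I$, for any small $\delta$. There the rate of descent is bounded below uniformly in $t\in[s,1]$. This gives the uniform margin. The lengths are bounded: away from $I$ by the lower bound on the gradient, and near $I$ because the curves are level lines of a compact family of nonconstant harmonic functions.

Complete the path by reflection in both axes. For $w\in\Omega$ we have $\ell_t(-\bar w)\le\ell_t(w)$, with a uniform gap near $I$. Replacing $w,t$ by $-w,-t$ gives (iii).
\end{proof}

\section{Delsarte's method for extremal codes}

Let $X$ be an extremal code and $M=|X|$. Let $G_k$ be the Gegenbauer polynomials for ${\bf S}^{n-1}$, with $G_k(1)=1$. Put
$$B=\frac1M\sum_{x\ne y}\delta_{x\cdot y},\qquad S_k=\frac1M\sum_{x,y}G_k(x\cdot y),\qquad c_k=\binom{m+k-1}k,$$
where the sums are over $x,y\in X$. The measure $B$ is supported on $[-1,s]$, and $0\le S_k\le S_0=M$ by Schoenberg's theorem. The generating function
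$$P_t(w):=(1-2tw+w^2)^{-m/2}=\sum_k c_kG_k(t)w^k$$
yields
\begin{equation}\label{id}
\sum_k S_kc_kw^k=P_1(w)+\int P_t(w)\,dB(t),\qquad |w|<1.
\end{equation}
Fix $x_1>\iota$ so large that the terms with $k>x_1m$ contribute at most $e^{-m}$ on $\D$. This tail is negligible in all estimates below. For $k\le x_1m$ we have $c_k=e^{m(h(k/m)+o(1))}$.

Choose $\vartheta=\vartheta(m)\in[0,2)$ so that $F(w)=w^\vartheta e^{-m\varphi(w)}$ is single-valued and even on $\D$. Then $F>0$ on $\pm I$, and $|F|$ is comparable to $e^{-mv}$. We shall integrate (\ref{id}) against multiples of $F$, moving each term to its own contour. The term $w^k$ goes to $\Gamma_{k/m}$, the term $P_t$ to $\tilde\Gamma_t$, and $P_1$ to the inner boundary. There, by Lemmas \ref{L3} and \ref{L4},
\begin{equation}\label{size}
|w^kF|=O(e^{-m\alpha(k/m)}),\qquad |P_tF|=O(e^{-mb(t)}),\qquad |P_1F|=O(1).
\end{equation}

\begin{lemma}\label{L5}
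$\displaystyle\quad\sum_{k\le x_1m}S_kc_ke^{-m\alpha(k/m)}+\int e^{-mb(t)}\,dB(t)\le e^{o(m)}.$
\end{lemma}

\begin{proof}
Suppose that along a subsequence the left side is $e^{m(\eta+o(1))}$ with $\eta>0$. Call a value of $x=k/m$ or of $t$ {\it heavy} if each of its neighbourhoods contributes $e^{m(\eta+o(1))}$ along some further subsequence.

\step1 Let $r$ be real, $r_*<|r|<s$. Integrate (\ref{id}) against $F(w)\,dw/(w-r)$ over the outer boundary. Move each term to its contour, indented by a circle of radius $1/m$ if it comes that close to $r$. Call the term {\it inner} if it crosses the pole, and {\it outer} otherwise. The residues and (\ref{size}) give
\begin{equation}\label{in}
\Bigl|\sum_{\rm inner}S_kc_kr^k-P_1(r)-\int_{\rm inner}P_t(r)\,dB\Bigr|\le e^{m(\eta+v(r)+o(1))}.
\end{equation}
By (\ref{id}) this is the same as
\begin{equation}\label{out}
\Bigl|\sum_{\rm outer}S_kc_kr^k-\int_{\rm outer}P_t(r)\,dB\Bigr|\le e^{m(\eta+v(r)+o(1))}.
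\end{equation}
Up to an ambiguity $o(1)$ at the endpoints, the outer terms are those with $k/m<u(|r|)$, those with $|t|\le s$, and those with $t<-s$, $\tilde r_t>|r|$.

\step2 {\it No $t\in[-s,s]$ is heavy.} Suppose $t$ is heavy.

First let $|t|<s$, and take $r=t$. The values near $t$ contribute at least $e^{m(\eta+R-o(1))}$ to $\int P_{t'}(r)\,dB(t')$ along a subsequence, and the integrand is positive. Use (\ref{out}) if $|r|>r_*$, and (\ref{id}) if $|r|\le r_*$; in (\ref{out}) we have $v(r)<R$. It suffices to show that the terms $S_kc_k|r|^k$ which occur have a sum at most $e^{m(\eta+R-c)}$ with $c>0$.

Choose a small $\varepsilon>0$ with $h(\varepsilon)<\eta/2$. The terms with $k\le\varepsilon m$ are bounded using $S_k\le M$. For the other terms with $x=k/m\le\iota$ we have $|r|\le r_x+o(1)$, so
$$\alpha(x)+x\log|r|\le v(r_\varepsilon)+o(1),\qquad v(r_\varepsilon)<R.$$
Terms with $x\ge\iota$ occur only if $|r|\le r_*$, and then $\alpha(x)+x\log|r|\le v(r_*)<R$. We have a contradiction.

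If $t=\pm s$, take $r$ close to $t$ with $|r|<s$. The integral in (\ref{out}) has exponent at least $\eta+v(r)+W_t(r)$. Here $W_t(r)>0$, and this exponent tends to $\eta+R$ as $r\to t$. The sum in (\ref{out}) has exponent at most $R+h(u(|r|))$, which tends to $R$. Again we have a contradiction.

\step3 {\it No $x\in[\iota,x_1]$ is heavy.} Suppose $x$ is heavy, and take $r=x/(1+x)$. The values of $k/m$ near $x$ contribute $e^{m(\eta+o(1))}(1-r)^{-m}$ to $\sum S_kc_kr^k$, whose terms are nonnegative. Note that $P_1(r)=(1-r)^{-m}$.

If $r\ge s$, this contradicts (\ref{id}), since $b(t)+\ell_t(r)\le R<-\log(1-r)$ for all $t$. If $r_*<r<s$, it contradicts (\ref{in}) and (\ref{vless}), since an inner $t$ satisfies $b(t)+\ell_t(r)\le v(\tilde r_t)\le v(r)+o(1)$. If $x=\iota$, use (\ref{in}) with $r$ slightly above $r_*$ instead. Then $\eta+h(\iota)+\iota\log r$ exceeds both $\eta+v(r)$ and $-\log(1-r)$, with the same contradiction.

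\step4 By compactness there are $\varepsilon,c>0$ such that the ranges $k/m\ge\iota-\varepsilon$ and $t\ge-s-\varepsilon$ contribute at most $e^{m(\eta-c)}$ to the left side in the lemma. We may assume $c<\eta$. Integrate (\ref{id}) against $(w+r_*/2)F(w)\,dw/(2\pi iw)$. By (\ref{size}), these ranges and $P_1$ give at most $e^{m(\eta-c+o(1))}$.

To the other terms we apply Laplace's method. By Lemma \ref{L4}, the modulus of the integrand is exponentially largest at nondegenerate real saddle points, which the contour can be taken to cross vertically. This situation is stable under small changes of the parameter, so the asymptotics are uniform on the compact ranges $[0,\iota-\varepsilon]$ and $[-1,-s-\varepsilon]$.

For $w^k$, with $x=k/m$, the two saddles give $e^{-m(\alpha(x)+o(1))}$ times
$$(r_x+r_*/2)+(-1)^k(r_*/2-r_x)\ \ge\ r_*.$$
For $P_t$ the single saddle gives $e^{-m(b(t)+o(1))}$ times $r_*/2-\tilde r_t\le-r_*/2$. So when all these terms are moved to the left side of (\ref{id}), they are all nonnegative. Hence they too contribute at most $e^{m(\eta-c+o(1))}$ to the left side in the lemma. This contradicts the choice of $\eta$.
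\end{proof}

\section{Proof of Lemma \ref{L1}}

\noindent{\bf 1.} Let $P(w)=\int_{[-s,s]}P_t(w)\,dB(t)$. By Lemma \ref{L5}, $|P|\le e^{m(V+o(1))}$. We show that this bound is attained on every open subarc $\Gamma$ of the outer arc of $\Omega$:
\begin{equation}\label{contact}
\sup_{w\in\Gamma}|P(w)|\,e^{-mV(w)}\ge e^{-o(m)}.
\end{equation}
Suppose that along a subsequence the supremum is at most $e^{-cm}$. We may assume that $s$ is not an endpoint of $\Gamma$.

Remove $\Gamma$ and its complex conjugate from $\partial\D$, and add the segment $-I$. The resulting compact set $\mathcal E$ has no interior. Its complement has two components, containing $0$ and $\infty$. By Mergelyan's theorem, every continuous function on $\mathcal E$ is a uniform limit of Laurent polynomials. The outer boundary is vertical at $s$, so $(\bar w-s)/(w-s)$ extends continuously to $\mathcal E$. Approximate it within $1/2$, symmetrize, and multiply by $(w-s)^2$. We get a Laurent polynomial $\psi$ with real coefficients such that
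$$\psi(s)=\psi'(s)=0,\qquad \Re\psi(w)\ge\tfrac12|w-s|^2\quad\mbox{on }\mathcal E.$$

Fix $x_0<\iota$ so that $\Re\psi>0$ on $\Gamma_x$ for all $x\ge x_0$. Choose $\varepsilon>0$ small, and then $\delta>0$ much smaller. Put $\tilde\varphi=\varphi+\varepsilon\psi+\delta(w-s)$, and integrate (\ref{id}) against $w^\vartheta e^{-m\tilde\varphi}\,dw/(2\pi iw)$. Call a quantity {\it negligible} if it is $O(e^{-c'm})$, where $c'>0$ may depend on $\varepsilon$ but not on small $\delta$. We estimate the terms by Lemma \ref{L5} and (\ref{size}).

The term $P_1$ and the terms with $k/m\ge x_0$ are negligible, since $\Re\psi>0$ on their contours. The terms with $t<-s$ are negligible by Lemma \ref{L4}(iii), since $\Re\psi>0$ near $-I$.

For $x=k/m<x_0$, the part of $\Gamma_x$ outside a fixed small disc about $r_x$ is negligible. Indeed, near $-r_x$ we have $\Re\psi>0$, and elsewhere $U_x$ is bounded away from zero. In the disc the saddle point stays real and nondegenerate, so its contribution is nonnegative by Laplace's method. For $k=0$ the saddle moves from $s$ to a point $s'>s$, and $s'\to s$ as $\delta\to0$. Put $\Theta=\Re\tilde\varphi-V$. As $S_0=M$ and $V(s')=R$, this term is $e^{-m(\Theta(s')+o(1))}$. Since $\Theta(s')\to0$ as $\delta\to0$, it dominates all negligible terms.

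It remains to integrate $P$ over the outer boundary. On $\Gamma$ and its conjugate the integral is negligible by our assumption. On the rest of the boundary, away from $s$, it is negligible because $\Re\psi>0$. Translate a short piece of the boundary around $s$ by $s'-s$; the two joining segments are also negligible. Along this piece $\Theta$ is symmetric about $s'$. Its second derivative is positive, since for $\delta=0$ we have $\Theta=\varepsilon\Re\psi$ there. So $\Theta>\Theta(s')$ on the piece except at $s'$. At $s'$ itself,
$$\max_{|t|\le s}\,(b(t)+\ell_t(s'))<R=V(s'),$$
because $s'>s$. By compactness, the integral of $P$ is exponentially smaller than $e^{-m\Theta(s')}$. This contradicts (\ref{id}), and (\ref{contact}) is proved.

\step2 Put
$$\Lambda(z)=\frac1{M^2}\sum_{x,y\in X}e^{mz\,x\cdot y},\qquad \Psi(\gamma)=\max_t\bigl(\gamma t+\tfrac12\log(1-t^2)\bigr).$$
Let $\Lambda_0$ be the part of $\Lambda$ with $|x\cdot y|\le s$. By Lemma \ref{L5}, for $0\le\Re z\le R/2$ the difference $\Lambda-\Lambda_0$ is exponentially small, and
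\begin{equation}\label{up}
|\Lambda_0(z)|,\ |\Lambda(z)|\le e^{m(\Psi(\Re z)+o(1))}.
\end{equation}
We claim that for each sufficiently small $\tau\ge0$, with $\gamma=\tau/(1-\tau^2)$, there are $\beta_n\to\beta(\tau)$ such that
\begin{equation}\label{low}
|\Lambda(\gamma+i\beta_n)|\ge e^{m(\Psi(\gamma)-o(1))}.
\end{equation}

Let $w$ be the point of the outer arc with $T=\tau$, so that $p=\gamma+i\beta(\tau)$. Let $\mathcal L$ be the path going from $0$ to $\gamma$ and then vertically upwards. At $w$ and at nearby points $\Im\zeta<0$, and Euler's integral for the gamma function gives
$$|P(w)|=\frac{M\,m^{m/2}}{|2w|^{m/2}\,\Gamma(m/2)}\Bigl|\int_{\mathcal L}z^{m/2-1}e^{-mz\zeta}\Lambda_0(z)\,dz\Bigr|.$$
By (\ref{up}) and Stirling's formula, the exponent of the integrand together with the prefactor is at most
$$R+\Psi(\Re z)+\tfrac12\log(e|z/w|)-\Re(z\zeta).$$
By (\ref{p}), this function equals $V(w)$ at $z=p$ and is stationary along $\mathcal L$ there. For $\tau=0$ it is $\frac12\log|z|-|z|/(2\beta_0)+{\rm const}$, so $p$ is its unique and nondegenerate maximum on $\mathcal L$. The same is then true for small $\tau$.

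Suppose $|\Lambda_0|\le e^{m(\Psi(\gamma)-c)}$ on a fixed interval of $\mathcal L$ around $p$, along a subsequence. Then $|P|e^{-mV}$ is exponentially small in a neighbourhood of $w$, contrary to (\ref{contact}). A diagonal argument gives (\ref{low}).

\step3 Let $\bf x$ have the uniform distribution $\mu$ on $\sqrt m\,X$. Denote the standard Gaussian measure by $g$. For $0\le r<1$, let $\mathcal M_r(x,\xi)$ be the density of $\sqrt r\,x+\sqrt{1-r}\,{\bf g}$ with respect to $g$, and let $f_r(\xi)=\int\mathcal M_r(x,\xi)\,d\mu(x)$. For $|x|^2=|y|^2=m$ and $\gamma=r/(1-r^2)$, a Gaussian integral gives
\begin{equation}\label{Mehler}
\int\mathcal M_r(x,\xi)\mathcal M_r(y,\xi)\,dg(\xi)=\frac{e^{\gamma x\cdot y-m\Psi(\gamma)}}{1-r^2}.
\end{equation}
By (\ref{up}), $\int f_r^2\,dg\le e^{o(n)}$ for $r$ in a fixed interval $[0,r_1]$.

Observe $\xi=\sqrt\tau\,{\bf x}+\sqrt{1-\tau}\,{\bf g}'$ and ${\bf x}+\sigma{\bf g}$, where ${\bf g}'$ is an independent copy of $\bf g$. This pair has as a sufficient statistic one observation of the first kind with parameter $r$, where $r/(1-r)=\tau/(1-\tau)+\sigma^{-2}$. Fix $\sigma$ large and $\tau_0\le1/2$ small, so that $r\le r_1$ and Step 2 applies for all $\tau\le\tau_0$.

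Let $\mu_\xi=\mathcal M_\tau(\cdot,\xi)\mu/f_\tau(\xi)$ be the law of $\bf x$ given $\xi$. If $\bf x$ were standard Gaussian, this conditional law would be that of ${\bf y}=\sqrt\tau\,\xi+\sqrt{1-\tau}\,{\bf g}'$, with $\xi$ now fixed. Let $\chi(\xi)\ge1$ be the squared $L^2$-norm of the density of ${\bf x}+\sigma{\bf g}$, ${\bf x}\sim\mu_\xi$, with respect to the law of ${\bf y}+\sigma{\bf g}$. Computing the norm of the joint density of the two observations in two ways, we get
$$\int f_\tau^2\,\chi\,dg=\int f_r^2\,dg\le e^{o(n)}.$$
On the other hand, (\ref{low}) and (\ref{Mehler}) give
$$\int f_\tau(\xi)^2\,\Bigl|\iint e^{i\beta_nx\cdot y}\,d\mu_\xi\,d\mu_\xi\Bigr|\,dg(\xi)\ge e^{-o(n)}.$$
So for some $\xi$ the modulus of the double integral is at least $e^{-o(n)}\chi(\xi)$. This gives both (\ref{res}) and $\chi(\xi)\le e^{o(n)}$. The latter implies (\ref{flat}) by the Cauchy--Schwarz inequality. For $\tau=0$ we have $\mu_\xi=\mu$. \qed

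\section{Proof of Lemma \ref{L2}}

Suppose that $X$ is such a sequence. Fix a large integer $L$. In this section $C$ denotes constants which may change from line to line. They depend only on $\sigma$ and $\beta(\cdot)$, and {\it not on $L$, $\tau$ or $n$}. The terms $o(n)$ may depend on $L$ and $\tau$.

We use two standard facts on finite subsets $Y$ of an abelian group \cite[Chapters 2, 6]{TV}. By the Balog--Szemer\'edi--Gowers theorem, if $y_1+y_2=y_3+y_4$ has at least $|Y|^3/\lambda$ solutions in $Y$, where $\lambda\ge2$, then some $Y'\subset Y$ has $|Y'|\ge\lambda^{-O(1)}|Y|$ and $|Y'-Y'|\le\lambda^{O(1)}|Y'|$. By the Pl\"unnecke--Ruzsa inequality, then also $|Y'+Y'-Y'|\le\lambda^{O(1)}|Y'|$.

\step1 A {\it net} is a set of at least $(L/C)^n$ points in the ball $|x|\le CL\sqrt n$, with mutual distances at least $\sqrt n/C$. It has at most $(CL)^n$ points. We identify a net with its uniform probability measure.

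Let $[x]\in{\bf Z}^n$ be the coordinatewise integer part of $Lx$. For large $L$ this map is injective on a net. For two nets write $P_1\sim P_2$ if the equation $[x_1]+[x_2]=[x_1']+[x_2']$ has at least $C^{-n}L^{3n}$ solutions with $x_j,x_j'\in P_j$. In that case some $d\in{\bf Z}^n$ has at least $C^{-n}L^n$ representations as $[x_1]-[x_2]$. Hence
\begin{equation}\label{shift}
P_1\sim P_2\quad\Longrightarrow\quad [P]\subset d+[P_2]\ \mbox{ for some $d$ and some net }P\subset P_1.
\end{equation}

Put $\hat\omega(\xi)=\int e^{i\xi\cdot x}d\omega(x)$. For a set $Y$ and a probability measure $\nu$, write $Y\perp\nu$ if there is a complex measure $\omega$ with $|\omega|\le\nu$ and $|\hat\omega|\ge e^{-o(n)}$ uniformly on $Y$. This relation passes to {\it all} subsets of $Y$. Also, $Y\perp\beta\nu$ is the same as $\beta Y\perp\nu$, where $\beta\nu$ denotes the dilate of $\nu$. We need three properties.

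\medskip\noindent(A) {\it If $\nu'$ is a probability measure on $Y$ and $Y\perp\nu$, then $Y'\perp\nu'$ for some $\nu$-large set $Y'$.}

Indeed, choose $\omega'$ with $|\omega'|=\nu'$ and $\int\hat\omega\,d\omega'=\int|\hat\omega|\,d\nu'$. Then $\int|\hat\omega'|\,d\nu\ge e^{-o(n)}$.

\medskip\noindent(B) {\it If $Y$ carries a flat measure $\mu$, and $Y\perp\nu_1$, $Y\perp\nu_2$, then there is a net $P$ with $P\perp\nu_1$, $P\perp\nu_2$.}

Let $\omega=\omega_1*\omega_2$, where the $\omega_j$ witness the hypotheses. Condition $\mu$ on a set of measure at least $1/4$ on which $\hat\omega$ lies in one quadrant. Then $|\int\hat\mu\,d\omega|=|\int\hat\omega\,d\mu|\ge e^{-o(n)}$. Let $\bf S$ be the sum of $L^2$ differences ${\bf x}-{\bf x}'$, all terms being independent with law $\mu$. By Jensen's inequality,
$${\rm E}\,\hat\nu_1({\bf S})\hat\nu_2({\bf S})=\int|\hat\mu|^{2L^2}d(\nu_1*\nu_2)\ge e^{-o(n)}.$$
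So $\bf S$ lies with probability $e^{-o(n)}$ in a set $Y_1$ with $Y_1\perp\nu_1$ and $Y_1\perp\nu_2$. Then ${\bf S}+\sigma{\bf g}$ lies with probability $e^{-o(n)}$ in the $2\sigma\sqrt n$-neighbourhood $Y_2$ of $Y_1$.

Replace the $2L^2$ terms of $\bf S$ by Gaussian ones, one at a time. At each step apply (\ref{flat}) conditionally on the other terms, and then the concavity of the square root. The probability remains $e^{-o(n)}$. The final Gaussian is centered, with variance between $L^2$ and $CL^2$ in each coordinate. Therefore the part of $Y_2$ in the ball of radius $CL\sqrt n$ has volume at least $(L/C)^n$. A maximal $\sqrt n$-separated subset of the corresponding part of $Y_1$ is the required net.

\medskip\noindent(C) {\it If $P,P_1,P_2$ are nets with $P\perp P_1$ and $P\perp P_2$, then $P_1\sim P_2$.}

This is a large sieve estimate. Let $\nu=P_1*P_2$, $\omega=\omega_1*\omega_2$ and $\omega_0=e^{|x|^2/2L^2}\omega$, so that $|\omega_0|\le C^n\nu$. Since $\hat\omega(p)={\rm E}\,\hat\omega_0(p+{\bf g}/L)$, we have
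$$|P|e^{-o(n)}\le\sum_{p\in P}|\hat\omega(p)|^2\le L^n\int|\hat\omega_0(\xi)|^2\sum_{p\in P}e^{-L^2|\xi-p|^2/2}\,d\xi.$$
As $|p|\le CL\sqrt n$, each term of the last sum is at most $C^ne^{-|\xi|^2/4L^2}e^{-|\xi-p|^2}$. By separation, $\sum_pe^{-|\xi-p|^2}\le C^n$. Evaluating the Gaussian integral, we get
$$C^{-n}L^{-n}\le\iint e^{-L^2|x-x'|^2}\,d\nu(x)\,d\nu(x').$$
Let $\pi(d)$ be the probability that $d=[x_1]+[x_2]-[x_1']-[x_2']$ for independent uniform $x_j,x_j'\in P_j$. The right side is at most $e^{4n}\sum_de^{-|d|^2/2}\pi(d)$. By the Cauchy--Schwarz inequality $\pi(d)\le\pi(0)$. So $\pi(0)\ge C^{-n}L^{-n}$, which is $P_1\sim P_2$.

\step2 {\it A reference net.} Let $\mu_X$ be the uniform measure on $X$; it is flat. By (\ref{res}) with $\tau=0$, a large subset $Y\subset X$ satisfies $Y\perp\beta_n\mu_X$. Applying (B) and dilating, we get a net $H_0\perp\mu_X$. By (A) and (B) there is a net $P\perp H_0$. So $H_0\sim H_0$ by (C). The two standard facts now give a net $H\subset H_0$ with
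\begin{equation}\label{H}
H\perp\mu_X,\qquad \bigl|[H]+[H]-[H]\bigr|\le(CL)^n.
\end{equation}

\step3 {\it For any net $H'\subset H$ and any $\tau\in[0,\tau_0]$ there are a net $P$ and numbers $\beta_n\to\beta(\tau)$ such that $P\perp H'$ and $[\beta_nP]$ lies in a translate of $[H]$.}

Since $H'\perp\mu_X$, (A) gives a large subset $X'\subset X$ with $X'\perp H'$. It is resonant; take $\mu$ and $\beta_n$ as in (\ref{res}). Some $\mu$-large set $Y\subset X'$ satisfies $Y\perp\beta_n\mu$. By (B) there is a net $P_1$ with
$$P_1\perp H',\qquad P_1\perp\beta_n\mu.$$
Thus $\beta_nP_1\perp\mu$. By (A) there is a $\mu$-large set $Y'\subset X'$ with $Y'\perp\beta_nP_1$, and still $Y'\perp H'$. By (B) there is a net $P_2$ with the same two properties. Now (C) gives $\beta_nP_1\sim H'$, and (\ref{shift}) gives the required $P\subset P_1$.

\step4 Apply Step 3 to $H$ with $\tau=0$, obtaining $P$ and $\beta_n$. By (A) there is a net $H'\subset H$ with $H'\perp P$. Apply Step 3 to $H'$ with some $\tau>0$, obtaining $P'$ and $\beta_n'$. By (A) there is a net $H''\subset H'$ with $H''\perp P'$, and also $H''\perp P$. Hence $P\sim P'$ by (C).

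By (\ref{shift}) there is a net $P''\subset P$ such that $[P'']$ lies in a translate of $[P']$. So each of the sets $\beta_nP''$ and $\beta_n'P''$ lies within distance $C\sqrt n/L$ of a translate of $[H]/L$. Therefore all the points
\begin{equation}\label{pts}
\beta_nx+(\beta_n'-\beta_n)y=\beta_nx+\beta_n'y-\beta_ny,\qquad x,y\in P'',
\end{equation}
lie within distance $C\sqrt n/L$ of one translate of $([H]+[H]-[H])/L$.

The constants do not depend on $\tau$. As $\beta(\cdot)$ is continuous and strictly decreasing, for large $L$ we can choose $\tau$ with $\beta(0)-\beta(\tau)=c/L$. Here $c>0$ is a constant, independent of $L$, so small that $(\beta_n'-\beta_n)P''$ has diameter less than half the separation of $\beta_nP''$. Then different pairs $(x,y)$ give points (\ref{pts}) at distance at least $\sqrt n/(CL)$. A ball of radius $C\sqrt n/L$ contains at most $C^n$ of them. By (\ref{H}),
$$(L/C)^{2n}\le|P''|^2\le(CL)^n.$$
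So $L\le C$, which is false for large $L$. \qed

\section{Concluding remarks}

Section 4 and the first two steps of Section 5 use only the constraints of Delsarte's linear program. The information that the program misses enters in Section 6, where we add code points to one another. Since the constant $c(s)$ is not computed, the theorem gives no new value of $k(n)$ in a specified dimension.

It would be interesting to find an explicit $c(1/2)$. A natural target is the exponent $\frac12\log(2e/\pi)=0.274208\ldots$, which Kominers has obtained for lattice kissing numbers (see \cite[Remark 1.4]{Sal1}).

The Cohn--Elkies exponent for sphere packings \cite[Chap.~1]{OAI} corresponds to the limit $s\to1$. Our gain is not known to be uniform in this limit, so the theorem does not improve that exponent. We leave open whether the same argument can be carried out directly for packings.

\end{document}
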